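\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=red]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Hz{$(\hbox{\bf H})$}
\def\E{\mathcal E}
\def\D{\mathcal D}
\def\P{\mathcal P}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\spt{{\rm spt}}
\def\la{\langle}
\def\ra{\rangle}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}
\newcommand{\res}{\mathop{\llcorner}\nolimits}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniqueness and radiality of minimizing measures]{On the uniqueness and radiality of minimizing measures for Morse and sub-Newtonian non-local energies}
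\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability measures which minimize an attractive--repulsive energy, when the energy is not convex and the repulsion is weaker than the Newtonian one. For a class of kernels described through their Fourier transform, we prove that the minimizer is unique up to translations, radial, and supported on a ball. The class contains the Morse potential in dimensions $2$ and $3$, for all the parameters which allow a non-trivial minimizer. In the same dimensions we obtain uniqueness and radiality for all the power laws $|x|^a/a-|x|^b/b$ with $2-N<b<a<2$; in higher dimensions we need $b\leq 4-N$. We also show that, for a sum of a positive and a negative power, radiality can fail already in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

A large group of individuals, repelling each other at short distance and attracting each other at long distance, is often seen to settle into a round and compact flock. In the continuum description, a flock is a minimizer of the energy
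\[
\E(\mu)=\iint_{\R^N\times\R^N} \bar g(y-x)\,d\mu(y)\,d\mu(x)
\]
in the class $\P$ of the probability measures on $\R^N$, where $\bar g$ is a radial kernel. Two families of kernels account for most of the literature. The first one, standard in the modelling of swarms since~\cite{LRC,DCBC}, is the \emph{Morse potential}
\begin{equation}\label{morse}
\bar g(x)=C_R\, e^{-|x|/\ell_R}-C_A\, e^{-|x|/\ell_A}\,,
\end{equation}
with four positive parameters. The second one consists of the \emph{power laws}
\begin{equation}\label{power}
\bar g(x)=\frac{|x|^a}a-\frac{|x|^b}b\,,\qquad -N<b<a\,,
\end{equation}
where $|x|^0/0$ stands for $\ln|x|$. For both families the existence of minimizers is well understood, see~\cite{CCP,SST}. The basic question is then whether the minimizer is really round, and whether there is only one.\par

The known answers mostly come from convexity. For the power laws with $b<2\leq a\leq 4$, the energy is strictly convex among measures with a given barycenter, and this yields uniqueness and radiality~\cite{BCT,Lop,CS}. Carazzato and Pratelli~\cite{CP}, whose paper is our starting point, treat in this way a general positive definite repulsion, and they raise the question of what survives without convexity. Since then, Shu~\cite{Shu1} has reached the exponents $a$ which are close enough to the interval $[2,4]$. For the Newtonian repulsion $b=2-N$, see also~\cite{FH,ST}.\par

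The Morse potential, in the range where flocks form, and the power laws with $a<2$ never give a convex energy, because their Fourier transform is negative at low frequencies. Moreover, the Morse potential with $N\geq 2$ and the power laws with $b>2-N$ are \emph{sub-Newtonian}, that is, superharmonic around the origin. Hence the maximum principle used in~\cite{CDM,CP} is not available for them either. Explicit equilibria for~(\ref{morse}) are known on the line~\cite{BT}. In the plane and in the space round flocks are observed numerically, but the rigorous results of~\cite{CMP,CHM} concern radial equilibria for a modified kernel. To our knowledge, neither radiality nor uniqueness of the minimizers was known for~(\ref{morse}).\par

Our goal is to prove both. They will follow from a general result, for which we need two classical notions. A function on $(0,+\infty)$ is \emph{completely monotone} if it has the form $\int e^{-\tau z}\,dm(\tau)$, and it is a \emph{Stieltjes function} if it has the form $c+\int (z+t)^{-1}\,dm(t)$, where $c\geq 0$ and $m$ is a positive measure on $[0,+\infty)$. We always suppose $N\geq 2$, we call $\P_{\rm rad}$ the set of the radial measures in $\P$, and we write $\hat g(\xi)=\int e^{-ix\cdot\xi}\bar g(x)\,dx$.
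\begin{itemize}
\item[\Hz] The function $\bar g:\R^N\to\R\cup\{+\infty\}$ is continuous and integrable, and
\[
\hat g(\xi)=\bigg(1-\frac{k(z)}z\bigg)\,\frac{S(z)}{z+\Lambda}\,,\qquad z=\lambda+|\xi|^2\,,
\]
where $\lambda>0$, $\Lambda\geq 0$, $S$ is a non-zero Stieltjes function, and $k$ is a completely monotone function with $k(\lambda)>\lambda$.
\end{itemize}
The inequality $k(\lambda)>\lambda$ just says that $\int\bar g<0$. The factor $S(z)/(z+\Lambda)$ describes the repulsion, which can be the inverse of an operator of any order between $2$ (the Newtonian case) and $4$.

\begin{main}[Uniqueness and radiality without convexity]\label{general}
Let $\bar g$ satisfy \Hz. Then $\E$ has a minimizer in $\P$, which is unique up to translations. This minimizer is radial, and its support is a closed ball of positive radius.
\end{main}

The main application is the following one.

\begin{main}[The Morse potential]\label{Morse}
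Let $N=2$ or $N=3$, and let $\bar g$ be given by~(\ref{morse}) with
\begin{align}\label{range}
\ell_R<\ell_A\,, && \frac{C_R}{\ell_R}>\frac{C_A}{\ell_A}\,, && C_R\,\ell_R^N<C_A\,\ell_A^N\,.
\end{align}
Then $\E$ has a minimizer in $\P$, which is unique up to translations, radial, and whose support is a closed ball of positive radius. If~(\ref{range}) fails and $\bar g\not\equiv 0$, then either there are no minimizers, or the minimizers are the Dirac masses.
\end{main}

The power laws do not satisfy \Hz, but many of them are limits of kernels which do.

\begin{main}[Sub-Newtonian power laws]\label{Power}
Let $\bar g$ be given by~(\ref{power}) with $2-N<b<a<2$.
\begin{enumerate}
\item If $b\leq 4-N$, the minimizer of $\E$ in $\P$ is unique up to translations and radial, and its support is a closed ball.
\item If $N=3$ and $b>1$, the minimizer is again unique up to translations and radial.
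\end{enumerate}
\end{main}

\begin{remark}[The power laws covered by Theorem~\ref{Power}]
Together with the convex range, Theorem~\ref{Power} gives uniqueness and radiality in dimensions $2$ and $3$ for every $2-N<b<2$ and every $b<a\leq 4$. For the model kernel $|x|^{-\alpha}+|x|^\beta$ of~\cite{CP}, with $0<\alpha<N-2$ and $0<\beta\leq 4$, one gets them whenever $\alpha\geq N-4$, hence always if $N\leq 4$.
\end{remark}

One may wonder whether a bound on the attraction is needed at all. Our last result shows that it is.

\begin{main}[Failure of radiality]\label{Break}
Let $\bar g(x)=|x|^{-\alpha}+|x|^\beta$, and assume either that $0<\alpha<N-3$, or that $N=3$ and $\alpha>0$ is small enough. Then, for every sufficiently large $\beta$, no minimizer of $\E$ in $\P$ is radial.
\end{main}

Burchard, Choksi and Hess-Childs~\cite{BCH} found this phenomenon for a fixed $\alpha$ and a large enough dimension, and we use their reduction to an isodiametric problem. Other examples of symmetry breaking are in~\cite{CFP,CL,Shu2}. Our results leave open the Morse potential and the range $4-N<b<a<2$ when $N\geq 4$, and they say nothing about local minimizers.\par

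Let us describe the idea behind Theorem~\ref{general}. Rearranging $\mu$ is of no use, since it increases the repulsion. We rearrange instead a potential $u=p\ast\mu$, where $p$ is the convolution square root of the repulsive kernel. In terms of $u$ the energy reads $\|u\|_{L^2}^2-\la u,K\ast u\ra$ with a decreasing kernel $K$, so it is lowered by the symmetric decreasing rearrangement $u^*$. The difficulty is that $u^*$ need not be the potential of a positive measure. We show that $u^*$ keeps a part of this property, namely, an inequality against radially decreasing test functions. Then, we solve an obstacle problem whose Lagrange multiplier is such a test function, and this produces a radial probability measure which does even better than $u^*$. The obstacle problem has order up to $4$. In place of the maximum principle, we use the fact that superpositions of equilibrium measures of concentric balls are stable under convolution with Yukawa kernels.\par

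The paper is organised as follows. Section~\ref{sec:general} contains the proof of Theorem~\ref{general}: we factorize the energy in Section~\ref{ssect:fact}, solve the obstacle problem in Section~\ref{ssect:balls}, prove the main inequality in Section~\ref{ssect:main}, and conclude in Section~\ref{ssect:pf}. Theorems~\ref{Morse} and~\ref{Power} are proved in Sections~\ref{sec:morse} and~\ref{sec:power}, and Theorem~\ref{Break} in Section~\ref{sec:break}.

\section{The proof of Theorem~\ref{general}\label{sec:general}}

In the whole section $\bar g$ satisfies \Hz. We denote by $\la\cdot,\cdot\ra$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\R^N)$, and by $B_r$ the open ball of radius $r$ centered at the origin. Radial functions are identified with functions of $r=|x|$.

\subsection{A factorization of the energy\label{ssect:fact}}

We will use the following standard facts, for which we refer to~\cite[Chapters~1--3, 6 and~7]{SSV}.
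\begin{itemize}
\item[(F1)] Stieltjes functions, and products of completely monotone functions, are completely monotone.
\item[(F2)] A positive function on $(0,+\infty)$ is a Stieltjes function if and only if it has a holomorphic extension to $\mathbb C\setminus(-\infty,0]$ with non-positive imaginary part in the upper half-plane.
\item[(F3)] If $1/P$ is a Stieltjes function, then $P(z)/z$ and $e^{-tP(z)}$, for $t>0$, are completely monotone.
\end{itemize}
Let $\gamma_\tau$ be the heat kernel, so that $\hat\gamma_\tau=e^{-\tau|\xi|^2}$ and $\gamma_0=\delta_0$. To a completely monotone function $\Phi(z)=\int e^{-\tau z}dm(\tau)$ we associate the positive measure
\[
[\Phi]=\int e^{-\lambda\tau}\,\gamma_\tau\,dm(\tau)\,,
\]
which has mass $\Phi(\lambda)$ and Fourier transform $\Phi(\lambda+|\xi|^2)$. It is the sum of $\Phi(+\infty)\delta_0$ and of a radial function, and this function is positive and strictly decreasing unless $\Phi$ is constant. We have $[\Phi_1\Phi_2]=[\Phi_1]\ast[\Phi_2]$, and by Tonelli's Theorem the corresponding densities agree at every point. We set
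\begin{align*}
P(z)=\sqrt{\frac{z+\Lambda}{S(z)}}\,, && p=[1/P]\,, && h=p\ast p\,, && K=[k(z)/z]\,.
\end{align*}
Notice that $1/P$ is a Stieltjes function by (F2). Thus $p,\,h$ and $K$ are positive, integrable and strictly radially decreasing functions, and $\hat g=(1-\hat K)\hat h$. Since $\hat K$ decreases strictly from $k(\lambda)/\lambda>1$ to $0$, there is $\xi_0>0$ such that
\begin{equation}\label{sign}
\hat g(\xi) \hbox{ has the same sign as } |\xi|-\xi_0\,.
\end{equation}

\begin{lemma}\label{fourier}
For every finite positive measure $\mu$ one has $\E(\mu)=(2\pi)^{-N}\int \hat g\,|\hat\mu|^2\,d\xi$. The energy is finite if and only if $u=p\ast\mu$ belongs to $L^2$, and in this case
\begin{equation}\label{factor}
\E(\mu)=\|u\|^2-\la u,K\ast u\ra\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $S$ and $k$ be the Laplace transforms of the measures $m_1$ and $m_2$. Then $S(z)/(z+\Lambda)$ and $k(z)/z$ are the Laplace transforms of the functions
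\begin{align*}
w_1(\tau)=\int_{[0,\tau]}e^{-\Lambda(\tau-t)}\,dm_1(t)\,, && w_2(\tau)=m_2([0,\tau])\,.
\end{align*}
Hence $\bar g=\int_0^\infty e^{-\lambda\tau}w(\tau)\gamma_\tau\,d\tau$, where $w(\tau)=w_1(\tau)-\int_0^\tau w_1(\tau-t)w_2(t)\,dt$ and $e^{-\lambda\tau}w$ is integrable. Since $w_1(\tau-t)\leq e^{\Lambda t}w_1(\tau)$ and $w_2$ is locally bounded, $w\geq 0$ in some interval $(0,\tau_0)$. In particular the integral is bounded from below and continuous with values in $\R\cup\{+\infty\}$, so it equals $\bar g$ everywhere. Now,
\begin{equation}\label{defG}
G_\mu(\tau):=\iint\gamma_\tau(y-x)\,d\mu(y)\,d\mu(x)=(2\pi)^{-N}\int e^{-\tau|\xi|^2}|\hat\mu|^2\,d\xi\,.
\end{equation}
The first claim follows by integrating in $\tau$, using Tonelli's Theorem on $(0,\tau_0)$ and Fubini's Theorem on $(\tau_0,+\infty)$. The other claims follow from Plancherel's Theorem, since $\hat K$ is bounded and vanishes at infinity.
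\end{proof}

We denote by $u^*$ the symmetric decreasing rearrangement of a function $u\geq 0$. The Riesz inequality says that $\la v,W\ast u\ra\leq\la v^*,W\ast u^*\ra$ for $u,\,v\geq 0$ vanishing at infinity and $W\geq 0$ radially non-increasing. In particular, for $W\in L^1$ and $u\in L^2$,
\[
\D_W(u):=\la u^*,W\ast u^*\ra-\la u,W\ast u\ra\geq 0\,.
\]
By a theorem of Lieb, if $W$ is strictly decreasing then $\D_W(u)=0$ only when $u$ is a translate of $u^*$. See~\cite[Theorems~3.7 and~3.9]{LL}.

\subsection{Equilibrium measures of balls and the obstacle problem\label{ssect:balls}}

For $t>0$, let $Y_t$ be the Yukawa kernel, defined by $\hat Y_t=(t^2+|\xi|^2)^{-1}$, and let $I_t$ be the radial solution of $\Delta I_t=t^2I_t$ with $I_t(0)=1$. We set $\kappa=\sqrt{\lambda+\Lambda}$ and $Y=Y_\kappa$, so that $h=Y\ast[S]$. For $\rho>0$, the function $e_\rho=\min\{1,Y/Y(\rho)\}$ satisfies
\[
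(\kappa^2-\Delta)e_\rho=\kappa^2\chi_{B_\rho}+\frac{|Y'(\rho)|}{Y(\rho)}\,\mathcal H^{N-1}\res\partial B_\rho\,.
\]
We call $\omega_\rho$ the probability measure obtained by normalizing the right hand side; it is the equilibrium measure of $\overline B_\rho$ for the kernel $Y$. Given a finite positive measure $\varpi$ on $(0,+\infty)$, we write
\[
\omega(\varpi)=\int\omega_\rho\,d\varpi(\rho)\,,
\]
which is a radial measure with the same mass as $\varpi$. Superpositions of equilibrium measures are familiar in logarithmic potential theory, see~\cite{BR}. What matters here is that they also behave well with respect to the kernels $Y_t$ with $t\neq\kappa$.

\begin{lemma}\label{cone}
Let $v=\chi_{B_\rho}$, or $v=Y_t\ast\omega_\rho$, for some $\rho,\,t>0$. Then $v=\omega(\varpi)$ for a finite positive measure $\varpi$ without atoms, which depends measurably on $\rho$ and $t$ and charges every open subinterval of $(0,\rho)$.
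\end{lemma}
\begin{proof}
Up to a positive factor, the function $\phi=Y\ast v$ is $Y\ast\chi_{B_\rho}$ or $Y_t\ast e_\rho$. Hence it is radial, integrable, of class ${\rm C}^1$ with bounded gradient, and it vanishes at infinity. The ratio $q=\phi'/Y'$ is then continuous in $(0,+\infty)$, and $q(0^+)=0$ because $N\geq 2$. We claim that $q$ is non-decreasing, and strictly increasing in $(0,\rho)$. Once this is shown, we have
\[
\phi(r)=\int_r^\infty q(y)\,|Y'(y)|\,dy=\int_0^\infty\min\{Y(r),Y(y)\}\,dq(y)=\int_0^\infty e_y(r)\,Y(y)\,dq(y)\,,
\]
and applying $\kappa^2-\Delta$ we get the thesis with $d\varpi(y)=\kappa^2\|e_y\|_{L^1}Y(y)\,dq(y)$.\par

To prove the claim we drop the positive factor, and we set $t=\kappa$ in the first case. In $B_\rho$ we have $(t^2-\Delta)\phi=1$, thus $\phi=t^{-2}-c_1I_t$, and $c_1>0$ because $\phi(0)<\int Y_t=t^{-2}$. By the equations for $I_t$ and $Y$, the function $r^{N-1}I_t'$ is positive and increasing, while $r^{N-1}|Y'|$ is positive and decreasing. So $q=c_1I_t'/|Y'|$ is strictly increasing in $(0,\rho)$.\par

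Outside of $B_\rho$, in the first case $\phi$ is a multiple of $Y$, so $q$ is constant. In the second case we can suppose $t\neq\kappa$, since $q$ depends continuously on $t$. Then, for $r>\rho$,
\begin{align*}
\phi=\frac{Y}{(t^2-\kappa^2)Y(\rho)}+c_2Y_t\,, && q'=c_2\bigg(\frac{Y_t'}{Y'}\bigg)'\,.
\end{align*}
If $t<\kappa$, then $c_2>0$ because $\phi>0$. If $t>\kappa$, then $c_2<0$ because
\[
\phi\leq\frac{Y_t\ast Y}{Y(\rho)}=\frac{Y-Y_t}{(t^2-\kappa^2)Y(\rho)}\,.
\]
Finally, $(Y_t'/Y')'$ has the sign of $W=r^{N-1}(Y_t''Y'-Y_t'Y'')$. Differentiating the equations for $Y_t$ and $Y$ we find $W'=(t^2-\kappa^2)r^{N-1}Y_t'Y'$. Since $W$ vanishes at infinity, it has the sign of $\kappa-t$, as $c_2$ does. Thus $q'>0$.
\end{proof}

We can now solve the obstacle problem. The measure $\nu$ below is the element of $\P$ for which $p\ast\nu$ is closest to $p\ast f$, and the important information is the monotonicity of $\phi$.

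\begin{prop}\label{obstacle}
Let $f\in L^1\cap L^2$ be strictly positive and radially non-increasing, with $\int f>1$. Then there are $R\geq 0$ and $\nu\in\P_{\rm rad}$, with $p\ast\nu\in L^2$, such that
\begin{enumerate}
\item $\spt(\nu)=\{|x|\leq R\}$, and on each compact subset of $B_R$ the measure $\nu$ is larger than a positive multiple of the Lebesgue measure;
\item the function $\phi=h\ast(f-\nu)$ coincides a.e. with a non-negative, radially non-increasing function, and
\begin{equation}\label{supphi}
\|\phi\|_{L^\infty}\leq\big\la p\ast\nu,\,p\ast(f-\nu)\big\ra\,.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
By the layer cake formula and Lemma~\ref{cone}, we have $f=\omega(\varpi_0)$, where $\varpi_0$ has no atoms and charges every open subinterval of $(0,+\infty)$. We fix $\overline R$ such that $\varpi_0((0,\overline R))>1$. We first solve the problem for the kernel $h_n=h+Y/n$, and then we let $n\to\infty$.

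\step{I}{Definition of the measures $\nu_n$.}
Fix $n\geq 1$. By (F2), $nS/(1+nS)$ is a Stieltjes function, hence
\[
J:=\bigg[\frac{nS}{1+nS}\bigg]=c\,\delta_0+\int Y_{\sqrt{\lambda+t}}\,dm(t)
\]
for some $c\geq 0$ and some positive measure $m$. The mass $j$ of $J$ is strictly less than $1$. Integrating the measures given by Lemma~\ref{cone}, we obtain a positive linear operator $T$ on the finite measures on $(0,+\infty)$ such that
\[
J\ast\omega(\varpi)=\omega(T\varpi)\,.
\]
This operator multiplies the mass by $j$, and it preserves the absence of atoms. Given $R\geq 0$, we define
\begin{align*}
\varpi_{i+1}=T\big(\varpi_i\res(R,+\infty)\big)\,, && \varpi=\sum\nolimits_{i\geq 0}\varpi_i\,,
\end{align*}
and we set $\nu_n=\omega\big(\varpi\res(0,R]\big)$ and $\eta_n=\omega\big(\varpi\res(R,+\infty)\big)$. By construction,
\begin{equation}\label{balance}
\nu_n+\eta_n=f+J\ast\eta_n\,.
\end{equation}
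We have $\varpi_i\leq T^i\varpi_0$, and this last measure has no atoms, does not depend on $R$, and has mass $j^i\int f$. By induction, each $\varpi_i$ and its restriction to $(R,+\infty)$ depend continuously on $R$ in total variation, and the series converges uniformly. So the mass of $\nu_n$ is a continuous function of $R$. It is $0$ for $R=0$, and it exceeds $1$ for $R=\overline R$. We choose $R=R_n\in(0,\overline R)$ so that $\nu_n\in\P_{\rm rad}$. Notice that $\nu_n$ is concentrated in $\overline B_{R_n}$.

\step{II}{The potential of $\nu_n$.}
The inverse of $\delta_0-J$ for the convolution is $\delta_0+n[S]$. Therefore~(\ref{balance}) gives $\eta_n/n=([S]+\delta_0/n)\ast(f-\nu_n)$, and convolving with $Y$ we find that at every point
\begin{align}\label{pointwise}
h_n\ast f=h_n\ast\nu_n+\phi_n\,, && \hbox{where }\ \phi_n=\frac 1n\,Y\ast\eta_n\,.
\end{align}
The function $\phi_n$ is an integrable, positive superposition of functions $e_\rho$ with $\rho>R_n$. Thus it is non-negative and radially non-increasing, and on $\overline B_{R_n}$ it equals its maximum $c_n$. Using twice that $h_n\ast\nu_n\leq h_n\ast f$, we get
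\[
\|p\ast\nu_n\|^2\leq\int h_n\ast\nu_n\,d\nu_n\leq\int h_n\ast f\,d\nu_n=\int(h_n\ast\nu_n)f\,dx\leq\la h_1\ast f,f\ra<+\infty\,.
\]
Let us write $Y=\tilde p\ast\tilde p$ with $\tilde p=[(z+\Lambda)^{-1/2}]$. Integrating~(\ref{pointwise}) with respect to $\nu_n$, we obtain
\begin{equation}\label{cn}\begin{split}
c_n&=\big\la p\ast\nu_n,\,p\ast(f-\nu_n)\big\ra+\frac 1n\,\big\la\tilde p\ast\nu_n,\,\tilde p\ast(f-\nu_n)\big\ra\\
&\leq\big\la p\ast\nu_n,\,p\ast(f-\nu_n)\big\ra+\frac{\|\tilde p\ast f\|^2}{4n}\,.
\end{split}\end{equation}

\step{III}{Passage to the limit.}
Up to a subsequence, $R_n\to R$ and $\nu_n$ weakly* converges to some $\nu\in\P_{\rm rad}$ concentrated in $\{|x|\leq R\}$. Since $\nu_n\geq\omega(\varpi_0\res(0,R_n])$, we have $\nu\geq\omega(\varpi_0\res(0,R])$. This gives~(1), because $\varpi_0$ charges every interval and $\omega_\rho$ has a positive constant density in $B_\rho$. Moreover, $p\ast\nu_n$ converges to $p\ast\nu$ weakly in $L^2$, and $\phi_n$ converges to $\phi$ in the sense of distributions. Hence $\phi$ is non-negative and radially non-increasing, and $\phi\leq\limsup c_n$. The estimate~(\ref{supphi}) follows from~(\ref{cn}) and from the weak lower semicontinuity of the norm.
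\end{proof}

\subsection{The main inequality\label{ssect:main}}

If $u=p\ast\mu$ and $\phi=p\ast v$, then formally $\la u,v\ra=\int\phi\,d\mu\leq\sup\phi$. The next lemma says that, when $\phi$ is radially decreasing, this inequality survives the rearrangement of $u$. It is in the spirit of Talenti's comparison theorem~\cite{Tal}, and the use of the Riesz inequality along a semigroup goes back to~\cite{ALT}.

\begin{lemma}\label{talenti}
Let $\mu\in\P$ be such that $u=p\ast\mu\in L^2$. Let $v\in L^2$ be such that $\phi=p\ast v$ is bounded, non-negative and radially non-increasing. Then $\la u^*,v\ra\leq\|\phi\|_{L^\infty}$.
\end{lemma}
\begin{proof}
For $t>0$, let $E_t=[e^{-tP}]$. By (F3), and since $P(+\infty)=+\infty$, this is a radially decreasing function with mass at most $1$. Taking the Fourier transform, we see that
\[
u-E_t\ast u=\int_0^tE_\tau\ast\mu\,d\tau\,,
\]
so this function is non-negative and has integral at most $t$. Given a ball $B$ centered at the origin, we take a set $A$ with $|A|=|B|$ and $\int_Au=\int_Bu^*$. The Riesz inequality gives $\int_AE_t\ast u\leq\int_BE_t\ast u^*$, and then
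\[
\int_B\big(u^*-E_t\ast u^*\big)\leq\int_A\big(u-E_t\ast u\big)\leq t\,.
\]
Integrating over the superlevel sets of $\phi$, which are centered balls, we deduce
\[
\bigg\la u^*,\,\frac{\phi-E_t\ast\phi}t\bigg\ra=\frac 1t\,\big\la u^*-E_t\ast u^*,\,\phi\big\ra\leq\|\phi\|_{L^\infty}\,.
\]
When $t\searrow 0$, the multiplier $(1-e^{-tP})/(tP)$ converges boundedly to $1$. Hence $(\phi-E_t\ast\phi)/t\to v$ in $L^2$, and the thesis follows.
\end{proof}

\begin{prop}[Symmetrization of a measure]\label{symm}
Let $\mu\in\P$ have finite energy, and let $u=p\ast\mu$. There is $\nu\in\P_{\rm rad}$, depending only on $u^*$ and satisfying property~(1) of Proposition~\ref{obstacle}, such that, calling $d=u^*-p\ast\nu$,
\begin{equation}\label{mainineq}
\E(\mu)-\E(\nu)\geq\D_K(u)+\|d\|^2+\la d,K\ast d\ra\,.
\end{equation}
The three terms on the right are non-negative. Moreover, $\bar g\ast\nu-p\ast K\ast d$ coincides a.e. with a radially non-decreasing function.
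\end{prop}
\begin{proof}
By (F1) and (F3) the function $k(z)P(z)/z$ is completely monotone, so we can define
\[
f=\big[k(z)P(z)/z\big]\ast u^*\,.
\]
Since $u$ is strictly positive and $\int u=1/P(\lambda)$, the function $f\in L^1\cap L^2$ is strictly positive and radially non-increasing, and $\int f=k(\lambda)/\lambda>1$. Let $\nu$ and $\phi$ be given by Proposition~\ref{obstacle}, and let $\tilde u=p\ast\nu$. Since $p\ast f=K\ast u^*$, we have $\phi=p\ast v$ with $v=K\ast u^*-\tilde u$. In particular $\bar g\ast\nu-p\ast K\ast d=-\phi$, which gives the last claim. By Lemma~\ref{talenti} and~(\ref{supphi}),
\[
\la u^*,v\ra\leq\|\phi\|_{L^\infty}\leq\la\tilde u,v\ra\,,
\]
that is, $\la d,v\ra\leq 0$. On the other hand, since $\|u\|=\|u^*\|$, by~(\ref{factor}) we have
\[\begin{split}
\E(\mu)-\E(\nu)&=\D_K(u)+\big(\|u^*\|^2-\|\tilde u\|^2\big)-\big(\la u^*,K\ast u^*\ra-\la\tilde u,K\ast\tilde u\ra\big)\\
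&=\D_K(u)+\big(\|d\|^2+2\la d,\tilde u\ra\big)-\big(2\la d,K\ast u^*\ra-\la d,K\ast d\ra\big)\\
&=\D_K(u)+\|d\|^2+\la d,K\ast d\ra-2\la d,v\ra\,.
\end{split}\]
This proves~(\ref{mainineq}). Its last term is non-negative because $\hat K>0$.
\end{proof}

\subsection{Conclusion of the proof\label{ssect:pf}}

It remains to compare two radial minimizers. For a signed measure $\sigma$ we write $Q(\sigma)=(2\pi)^{-N}\int\hat g\,|\hat\sigma|^2\,d\xi$. By Lemma~\ref{fourier}, for any $\mu',\,\mu''\in\P$ with compact support and finite energy we have
\begin{equation}\label{parall}
\E(\mu')+\E(\mu'')-2\,\E\bigg(\frac{\mu'+\mu''}2\bigg)=\frac 12\,Q(\mu'-\mu'')\,.
\end{equation}

\begin{lemma}\label{unique}
Let $\mu_1,\,\mu_2\in\P_{\rm rad}$ be two minimizers of $\E$ in $\P$, both concentrated in $\overline B_R$ for some $R>0$. Assume that on each compact subset of $B_R$ the measure $\mu_2$ is larger than a positive multiple of the Lebesgue measure. Then $\mu_1=\mu_2$.
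\end{lemma}
\begin{proof}
Let $\sigma=\mu_1-\mu_2$. By~(\ref{parall}) and minimality, $Q(\sigma)\leq 0$. If $\varphi\in{\rm C}^\infty_c(B_R)$ has zero integral, then $\mu_2\pm\eps\varphi\in\P$ for small $\eps$, and~(\ref{parall}) applied to these two measures gives $Q(\varphi)\geq 0$. Consider now the radial vector field with divergence $\sigma$, namely,
\[
X(x)=\frac{\sigma(B_{|x|})}{\mathcal H^{N-1}(\S^{N-1})}\,\frac x{|x|^N}\,.
\]
It is integrable and odd, it vanishes outside of $\overline B_R$, and $|\hat X|=|\hat\sigma|/|\xi|$. For $0<t<1$, a fine enough mollification of a component $X_i(\cdot/t)$ is an admissible function $\varphi$. We have $|\hat g(\xi/t)|\leq C\hat h(\xi)$, because $\hat h$ is radially decreasing, and $\hat h|\hat X|^2$ is integrable. By the Dominated Convergence Theorem we can remove the mollification and then let $t\nearrow 1$, finding $Q(X_i)\geq 0$. As a consequence,
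\[
(2\pi)^{-N}\int\bigg(\frac 1{\xi_0^2}-\frac 1{|\xi|^2}\bigg)\hat g(\xi)\,|\hat\sigma(\xi)|^2\,d\xi=\frac{Q(\sigma)}{\xi_0^2}-\sum_{i=1}^NQ(X_i)\leq 0\,.
\]
By~(\ref{sign}), the coefficient of $|\hat\sigma|^2$ is strictly positive almost everywhere. Hence $\sigma=0$.
\end{proof}

We also need a simple observation. Since $N\geq 2$, for $\xi\neq 0$ the spherical means of $x\mapsto e^{-ix\cdot\xi}$ vanish at infinity. So, if a sequence $\nu_n\in\P_{\rm rad}$ weakly* converges to a measure $\nu$, possibly with smaller mass, then
\begin{equation}\label{radconv}
\hat\nu_n(\xi)\to\hat\nu(\xi)\qquad\hbox{for every }\xi\neq 0\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general}]
Since $\hat g(0)<0$, testing with a wide Gaussian shows that $\inf_\P\E<0$. By Proposition~\ref{symm} there is a minimizing sequence in $\P_{\rm rad}$. By~(\ref{radconv}), (\ref{sign}) and Fatou's Lemma, a weak* limit point of it has energy at most $\inf_\P\E$. Since $\E$ is $2$-homogeneous and the infimum is negative, the limit has unit mass, so it is a minimizer.\par

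Let now $\mu$ be any minimizer, and let $\nu$ be given by Proposition~\ref{symm}. Then $\D_K(u)=0$ and $d=0$. By Lieb's theorem, $p\ast\mu$ is a translate of $u^*=p\ast\nu$, and since $\hat p>0$ we deduce that $\mu$ is a translate of $\nu$.\par

The radius of $\spt(\nu)$ is positive, because $\delta_0$ is not a minimizer. Indeed, if $\E(\delta_0)$ is finite then $\hat g\in L^1$, and since $\hat g\geq c|\xi|^{-4}$ at infinity, by Fatou's Lemma
\[
\frac{\bar g(0)-\bar g(x)}{|x|^2}=(2\pi)^{-N}\int\hat g(\xi)\,\frac{1-\cos(x\cdot\xi)}{|x|^2}\,d\xi\to+\infty\qquad\hbox{as }x\to 0\,.
\]
Thus $(\delta_0+\delta_x)/2$ has smaller energy than $\delta_0$ for small $x\neq 0$. Finally, any two centered minimizers coincide by Lemma~\ref{unique}, applied with the larger of the two radii.
\end{proof}

\section{The proof of Theorem~\ref{Morse}\label{sec:morse}}

This short section consists in checking that the Morse potential satisfies \Hz.

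\begin{proof}[Proof of Theorem~\ref{Morse}]
The Fourier transform of $e^{-|x|/\ell}$ is $c_N\ell^{-1}(\ell^{-2}+|\xi|^2)^{-s}$, where $c_N>0$ and $s=(N+1)/2\in(1,2]$. Assume the first two inequalities in~(\ref{range}), and set
\begin{align*}
\lambda=\ell_A^{-2}\,, && \Lambda=\ell_R^{-2}-\ell_A^{-2}>0\,, && A=\frac{c_NC_R}{\ell_R}>B=\frac{c_NC_A}{\ell_A}\,.
\end{align*}
With $z=\lambda+|\xi|^2$, we have $\hat g=A(z+\Lambda)^{-s}-Bz^{-s}$. This has the form required in \Hz, with
\begin{align*}
S(z)=(A-B)(z+\Lambda)^{1-s}\,, && k(z)=\frac{sB}{A-B}\int_0^\Lambda\bigg(1+\frac tz\bigg)^{s-1}dt\,.
\end{align*}
Since $0<s-1\leq 1$, both $(z+\Lambda)^{1-s}$ and $(1+t/z)^{s-1}$ are Stieltjes functions by (F2). In particular $k$ is completely monotone. The condition $k(\lambda)>\lambda$ means $\hat g(0)<0$, which is the third inequality in~(\ref{range}). So Theorem~\ref{general} applies when~(\ref{range}) holds.\par

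Let us consider the other parameters, noticing that always $\inf_\P\E\leq 0$. If only the third inequality fails, then $\hat g>0$ outside of the origin, so $\E>0$ on $\P$ and there is no minimizer. If $\ell_R<\ell_A$ and the second inequality fails, then $\bar g$ is strictly radially increasing, so the minimizers are the Dirac masses. Finally, let $\ell_R\geq\ell_A$. If $C_R>C_A$ then $\bar g>0$ and there is no minimizer, while if $C_R\leq C_A$ and $\bar g\not\equiv 0$ then the origin is the only minimum point of $\bar g$, and the minimizers are again the Dirac masses.
\end{proof}

\section{The proof of Theorem~\ref{Power}\label{sec:power}}

In this section $\bar g$ is given by~(\ref{power}) with $2-N<b<a<2$. Minimizers exist and have compact support by~\cite[Theorem~1.4]{CCP}. The potential $\psi_\mu=\bar g\ast\mu$ of a minimizer satisfies
\begin{align}\label{EL}
\psi_\mu\geq\E(\mu)\quad\hbox{a.e. in }\R^N\,, && \psi_\mu\leq\E(\mu)\quad\hbox{on }\spt(\mu)\,,
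\end{align}
see for instance~\cite[Section~3.1]{CP}. The two cases of the theorem need different arguments.

\subsection{The case $b\leq 4-N$}

We set $s=(N+b)/2\in(1,2]$ and $s'=(N+a)/2$. The function
\[
w(\tau)=\frac{\tau^{s-1}}{\Gamma(s)}-\frac{\tau^{s'-1}}{\Gamma(s')}
\]
is positive up to some $\tau_0$ and negative afterwards. For $0\leq\lambda<1$ we define
\begin{equation}\label{glambda}
\bar g_\lambda(x)=\int_0^\infty e^{-\lambda\tau}w(\tau)\Big(\gamma_\tau(x)-\chi_{\{\tau>\tau_0\}}\gamma_\tau(0)\Big)\,d\tau\,,
\end{equation}
and we call $\E_\lambda$ the corresponding energy. The integrand is non-negative, so $\bar g_\lambda$ increases to $\bar g_0$ when $\lambda\searrow 0$. By scaling, the radial derivative of $\bar g_0$ is $c'r^{a-1}-cr^{b-1}$ with $c,\,c'>0$. Up to a dilation, a positive factor and an additive constant, we can then assume that $\bar g=\bar g_0$. We write
\begin{align*}
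\hat g_\lambda(\xi)=z^{-s}-z^{-s'}\quad\hbox{with }z=\lambda+|\xi|^2\,, && \hat g(\xi)=|\xi|^{-N-b}-|\xi|^{-N-a}\,.
\end{align*}
For $\lambda>0$, the kernel $\bar g_\lambda$ is the sum of an irrelevant constant and of an integrable function with Fourier transform $\hat g_\lambda$.

\begin{lemma}\label{powerH}
For $0<\lambda<1$, the function $\hat g_\lambda$ has the form required in \Hz. Here $S$ and $\Lambda$ do not depend on $\lambda$, and $k(z)/z=z^{-\theta}$ with $\theta=\max\{1,s'-s\}$.
\end{lemma}
\begin{proof}
The function $k(z)=z^{1-\theta}$ is completely monotone, and $k(\lambda)>\lambda$. If $s'-s\geq 1$, it is enough to take $\Lambda=0$ and $S(z)=z^{1-s}$. If $s'-s<1$, so that $s'<3$, we need $\Lambda\geq 0$ such that
\[
S(z)=\frac{(z+\Lambda)(z^{1-s}-z^{1-s'})}{z-1}
\]
is a Stieltjes function. Call $A=\sin(\pi(2-s))$ and $A'=\sin(\pi(2-s'))$. If $s'\geq 2$, then $A\geq 0\geq A'$ and we take $\Lambda=0$. If $s'<2$, then $A,\,A'>0$ and we take $\Lambda=(A'/A)^{1/(s'-s)}$. In both cases, the numerator of $S$ is a combination of powers $z^y$ with $|y|<1$, whose coefficients add up to $0$. The classical formula
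\[
\frac{z^y-1}{z-1}=\frac{\sin(\pi y)}\pi\int_0^\infty\frac{t^y\,dt}{(1+t)(z+t)}\,,\qquad |y|<1\,,
\]
then gives
\[
S(z)=\frac 1\pi\int_0^\infty\frac{(t-\Lambda)\big(At^{1-s}-A't^{1-s'}\big)}{(1+t)(z+t)}\,dt\,,
\]
and the integrand is non-negative by the choice of $\Lambda$.
\end{proof}

We denote by $p_\lambda$ and $K_\lambda$ the kernels of Section~\ref{ssect:fact} corresponding to $\bar g_\lambda$. Notice that $P(z)^{-2}=(z^{-s}-z^{-s'})/(1-z^{-\theta})$ is decreasing, and that it behaves as $z^{\theta-s'}$ near $0$ and as $z^{-s}$ at infinity.

\begin{proof}[Proof of Theorem~\ref{Power}, case~(1)]
Let $\mu$ be a minimizer. For $0<\lambda<1$ we set $u_\lambda=p_\lambda\ast\mu$, and we call $\nu_\lambda$ and $d_\lambda$ the objects given by Proposition~\ref{symm} for the kernel $\bar g_\lambda$. We work along a sequence $\lambda\searrow 0$ such that $\nu_\lambda$ weakly* converges to a measure $\nu$, with mass $m\leq 1$.

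\step{I}{The right hand side of~(\ref{mainineq}) tends to $0$.}
Let $L=\int_{\tau_0}^\infty|w(\tau)|\gamma_\tau(0)\,d\tau$, which is the limit of $\bar g$ at infinity. We have $L\geq\E(\mu)$. Indeed, $L=+\infty$ if $a\geq 0$, while if $a<0$ then $L$ is the limit of the energies of larger and larger dilations of $\mu$. By~(\ref{defG}) and~(\ref{radconv}), $G_{\nu_\lambda}(\tau)\to G_\nu(\tau)$ for every $\tau>0$. Hence Fatou's Lemma gives
\[\begin{split}
\liminf\E_\lambda(\nu_\lambda)&\geq\int_0^\infty w(\tau)\Big(G_\nu(\tau)-\chi_{\{\tau>\tau_0\}}\gamma_\tau(0)\Big)\,d\tau\\
&=\E(\nu)+(1-m^2)L\geq m^2\E(\mu)+(1-m^2)L\geq\E(\mu)\,.
\end{split}\]
Since $\E_\lambda(\mu)\leq\E(\mu)$, we deduce from~(\ref{mainineq}) that
\begin{align}\label{tozero}
\D_{K_\lambda}(u_\lambda)\to 0\,, && \|d_\lambda\|\to 0\,, && \la d_\lambda,K_\lambda\ast d_\lambda\ra\to 0\,.
\end{align}

\step{II}{Up to a translation, $\mu=\nu$; in particular $\mu$ is radial.}
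The function $\hat\mu/P(|\xi|^2)$ belongs to $L^2$. At infinity this is true because $\mu$ has finite energy, and near the origin because $P(|\xi|^2)^{-2}\leq C|\xi|^{2-N-a}$ and $a<2$. Therefore $u_\lambda$ converges in $L^2$ to the function $u\geq 0$ with $\hat u=\hat\mu/P(|\xi|^2)$, and then $u_\lambda^*\to u^*$ in $L^2$. For $\lambda<1/2$ the function $K_\lambda-K_{1/2}$ is positive and radially decreasing, so
\[
\D_{K_{1/2}}(u)=\lim\D_{K_{1/2}}(u_\lambda)\leq\lim\D_{K_\lambda}(u_\lambda)=0\,.
\]
By Lieb's theorem we can translate $\mu$ so that $u=u^*$, and this does not affect $\nu_\lambda$ and $d_\lambda$. Then $p_\lambda\ast\nu_\lambda=u_\lambda^*-d_\lambda\to u$ in $L^2$. By~(\ref{radconv}), this implies $\hat\nu=\hat\mu$.

\step{III}{The potential $\psi_\mu$ is radially non-decreasing.}
Let $\zeta$ be a real function with $|\zeta(x)|\leq C(1+|x|)^{-N-2}$ and $|\hat\zeta(\xi)|\leq C\min\{|\xi|^2,|\xi|^{-N}\}$, so in particular $\int\zeta=0$. We have $0\leq\bar g_\lambda\leq\bar g$ and $|\hat g_\lambda|\leq|\xi|^{-N-b}+|\xi|^{-N-a}$. Since $a<2$, we can use the Dominated Convergence Theorem in Parseval's identity for $\int(\bar g_\lambda\ast\mu)\zeta$ and for $\int(\bar g_\lambda\ast\nu_\lambda)\zeta$, obtaining
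\begin{equation}\label{parseval}
\int\psi_\mu\,\zeta\,dx=(2\pi)^{-N}\int\hat g\,\hat\mu\,\overline{\hat\zeta}\,d\xi=\lim\int(\bar g_\lambda\ast\nu_\lambda)\,\zeta\,dx\,.
\end{equation}
Moreover $\hat K_\lambda\hat p_\lambda^{\,2}\leq C|\xi|^{-N-a}$, so by the Cauchy--Schwarz inequality and~(\ref{tozero})
\[
\big|\la p_\lambda\ast K_\lambda\ast d_\lambda,\zeta\ra\big|^2\leq C\,\la d_\lambda,K_\lambda\ast d_\lambda\ra\int|\xi|^{-N-a}|\hat\zeta|^2\,d\xi\to 0\,.
\]
We apply this to $\zeta={\rm div}(\varphi\,x)$, with $\varphi\in{\rm C}^\infty_c(\R^N)$ radial and non-negative; this is allowed, because $\zeta$ is radial with zero integral. By the last claim of Proposition~\ref{symm}, $\int(\bar g_\lambda\ast\nu_\lambda-p_\lambda\ast K_\lambda\ast d_\lambda)\zeta\leq 0$. In the limit we get $\int\psi_\mu\zeta\leq 0$, that is, $x\cdot\nabla\psi_\mu\geq 0$ in the sense of distributions. Since $\mu$ is radial and $b>1-N$, the function $\psi_\mu$ is continuous outside of the origin, so it is non-decreasing in $r\in(0,+\infty)$.

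\step{IV}{The support of $\mu$ is a ball.}
Let $R=\max\{|x|:\,x\in\spt(\mu)\}$, which is positive since $\bar g$ is not minimal at the origin. By~(\ref{EL}) and Step~III, the function $\psi_\mu-\E(\mu)$ vanishes a.e. in $B_R$ and is non-negative outside. Take $0\leq\varphi\in{\rm C}^\infty_c(B_R)$, and let $\zeta=(-\Delta)^s\varphi$. If $s=2$, then $\zeta=0$ outside of $B_R$. If $1<s<2$, then outside of $B_R$ we have $(-\Delta)^{s-1}\varphi=-c|x|^{2-N-2s}\ast\varphi$, thus $\zeta=c'|x|^{-N-2s}\ast\varphi\geq 0$, with $c,\,c'>0$. In both cases~(\ref{parseval}) can be applied, and since $0<a-b<N$ it gives
\[\begin{split}
0\leq\int\big(\psi_\mu-\E(\mu)\big)\zeta\,dx&=(2\pi)^{-N}\int\big(1-|\xi|^{b-a}\big)\hat\mu\,\overline{\hat\varphi}\,d\xi\\
&=\int\varphi\,d\mu-c''\iint\frac{\varphi(x)}{|x-y|^{N-a+b}}\,d\mu(y)\,dx
\end{split}\]
with $c''>0$. Hence in $B_R$ the measure $\mu$ is larger than $c''(2R)^{a-b-N}$ times the Lebesgue measure, and $\spt(\mu)=\overline B_R$.

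\step{V}{Uniqueness.}
It is enough to notice that the proof of Lemma~\ref{unique} works also for the present kernel. Property~(\ref{sign}) holds with $\xi_0=1$. The role of $\hat h$ is played by $M(\xi)=|\xi|^{-N-b}+|\xi|^{-N-a}$. Indeed, if $\sigma$ is a difference of compactly supported probability measures with finite energy, then $\hat\sigma=O(|\xi|)$ near the origin, so $M|\hat\sigma|^2$ is integrable; the same is true for $M|\hat X|^2$, since $X$ is odd and compactly supported. Finally, (\ref{parall}) follows from~(\ref{glambda}) and Fubini's Theorem, by integrating against $w$ the corresponding identity for the quadratic forms~(\ref{defG}).
\end{proof}

\subsection{The case $N=3$ and $b>1$}

Here the repulsion has order larger than $4$, so the previous method does not apply. On the other hand, the energy turns out to be convex among measures whose support is as small as that of a minimizer. This strategy is due to Shu~\cite{Shu1}, who used it for $a$ close to $2$; the explicit constants below cover all the exponents $1<b<a<2$. After a rescaling we assume that $\bar g(x)=|x|^a-|x|^b$, and we extend $\E$ to compactly supported signed measures.

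\begin{lemma}\label{small}
Let $N=3$ and $1<b<a<2$. Let $\sigma\neq 0$ be a signed measure with $\int d\sigma=0$ and $\int x\,d\sigma=0$, whose support has diameter at most $D=11/10$. Then $\E(\sigma)>0$.
\end{lemma}
\begin{proof}
For $e\in\S^2$, the image of $\sigma$ under $x\mapsto x\cdot e$ is the second derivative of a Lipschitz function $F_e$ supported in an interval of length $D$. Moreover, $F_e\not\equiv 0$ for a non-empty open set of directions. Let $M_r=\int_\R|y|^r|\hat F_e(y)|^2\,dy$. For $1<c<2$, the average of $|x\cdot e|^c$ over $\S^2$ is $|x|^c/(c+1)$, and
\[
|t|^c=\frac{\Gamma(c+1)\sin(\pi c/2)}\pi\int_\R\frac{1-\cos(ty)}{|y|^{1+c}}\,dy\,.
\]
Therefore, calling $C(c)=\Gamma(c+2)\sin(\pi c/2)$, the number $\pi\E(\sigma)$ is the average over $\S^2$ of
\[
C(b)M_{3-b}-C(a)M_{3-a}\,.
\]
For $0<r<2$ one has $(-\Delta)^{r/2}(1-t^2)_+^{r/2}=\Gamma(r+1)$ in $(-1,1)$, see~\cite{Get}. Testing this with the first Dirichlet eigenfunction, which is positive, we see that the first eigenvalue of $(-\Delta)^{r/2}$ in $(-1,1)$ is at least $\Gamma(r+1)$. With $r=3-b$, this means that
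\[
M_{3-b}\geq\ell^{\,3-b}M_0\,,\qquad\hbox{where }\ \ell=\frac 2D\,\Gamma(4-b)^{1/(3-b)}\,.
\]
By H\"older's inequality we deduce $M_{3-a}\leq\ell^{\,b-a}M_{3-b}$. It is then enough to check that $C(a)/C(b)<\ell^{\,a-b}$, and in turn that $(\ln C)'<\ln\ell$ in $[b,a]$. The function $\Psi=\Gamma'/\Gamma$ is concave, with $\Psi(3)<0.93$ and $\Psi'(3)<0.4$. Hence for $c\in[b,a]$
\[
(\ln C)'(c)=\Psi(c+2)-\frac\pi 2\tan\frac{\pi(c-1)}2\leq 0.93+\bigg(0.4-\frac{\pi^2}4\bigg)(c-1)\leq 0.93-2(b-1)\,.
\]
On the other hand, $\ln\Gamma(4-b)$ is positive, and by convexity it is at least $\ln 2-(b-1)$. Thus
\[
\ln\ell\geq\ln\frac 2D+\frac{\ln\Gamma(4-b)}2\geq\frac 32\ln 2-\ln\frac{11}{10}-\frac{b-1}2>0.94-\frac{b-1}2\,,
\]
and the proof is concluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Power}, case~(2)]
Since $\E$ is a quadratic form, (\ref{parall}) holds with $\E$ in place of $Q$. Let $\mu$ be a minimizer with barycenter at the origin. Given $x,\,y\in\spt(\mu)$, let $\mu_x$ and $\mu_y$ be the normalized restrictions of $\mu$ to small balls around $x$ and $y$. As in~\cite{CFP}, we notice that $\mu\pm\eps(\mu_x-\mu_y)\in\P$ for small $\eps$, so $\E(\mu_x-\mu_y)\geq 0$. Shrinking the balls, we get $\bar g(y-x)\leq 0$. Hence $\spt(\mu)$ has diameter at most $1$.\par

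If $\mu'$ is the image of $\mu$ under a rotation, then $\E(\mu-\mu')\leq 0$ by minimality. If the rotation is close to the identity, Lemma~\ref{small} gives $\mu'=\mu$. These rotations generate all the others, so $\mu$ is radial, and then it is concentrated in $\overline B_{1/2}$. Consequently, Lemma~\ref{small} applies also to the difference of any two centered minimizers, which must then coincide.
\end{proof}

\section{On the failure of radiality\label{sec:break}}

In this last section we prove Theorem~\ref{Break}. We write $\mathcal I_\alpha(\mu)=\iint|y-x|^{-\alpha}\,d\mu\,d\mu$, and we call $\sigma$ the uniform probability measure on $\S^{N-1}$. For $0<\alpha\leq N-2$, it is classical that $\sigma$ minimizes $\mathcal I_\alpha$ among the probability measures on $\overline B_1$, see~\cite[Chapter~II]{Lan}. We first show that this can become false if only the diameter is prescribed.

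\begin{lemma}\label{isodiam}
Let $N$ and $\alpha$ be as in Theorem~\ref{Break}. There is $\mu\in\P$ whose support has diameter less than $2$ and such that $\mathcal I_\alpha(\mu)<\mathcal I_\alpha(\sigma)$.
\end{lemma}
\begin{proof}
Let $v$ be a spherical harmonic of odd degree $\ell$ with $\int v^2\,d\sigma=1$, so that $\int|\nabla v|^2\,d\sigma=L:=\ell(\ell+N-2)$. For a small $\eps>0$ and for $\theta\in\S^{N-1}$ we set
\begin{align*}
u=\eps v-\frac{\eps^2}2\big(v^2+|\nabla v|^2\big)\,, && \Phi(\theta)=e^{u(\theta)}\theta\,.
\end{align*}
If $\theta$ and $\theta'$ form an angle $\delta<\pi/2$, then
\[\begin{split}
\ln\big(\Phi(\theta')\cdot\theta\big)&\leq u(\theta)+\delta|\nabla u(\theta)|+C\eps\delta^2-\frac{\delta^2}2\\
&\leq u(\theta)+\frac{\eps^2}2|\nabla v(\theta)|^2+O(\eps^3)=\ln\big(1+\eps v(\theta)\big)+O(\eps^3)\,.
\end{split}\]
So the support function of the image of $\Phi$ is at most $1+\eps v+O(\eps^3)$. Since $v$ is odd, this image has diameter at most $2+O(\eps^3)$. It is then enough to find a measure on it with a gain of order $\eps^2$, and to rescale. Writing $u'=u(\theta')$, we have
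\begin{equation}\label{distance}
|\Phi(\theta)-\Phi(\theta')|^2=e^{u+u'}\bigg(|\theta-\theta'|^2+4\sinh^2\frac{u-u'}2\bigg)\,.
\end{equation}

Assume first that $0<\alpha<N-3$. Let $t=1+L$, and let $\mu$ be the image under $\Phi$ of the probability measure $Z^{-1}(1+t\eps v)e^{\alpha u/2}\sigma$, where
\[
Z=1+\eps^2\bigg(\frac{\alpha t}4+\frac{\alpha^2}8\bigg)+O(\eps^3)\,.
\]
By the Funk--Hecke formula, $\mathcal I_\alpha(v\sigma)=c_\ell\,\mathcal I_\alpha(\sigma)$ with
\[
c_\ell=\prod_{i=0}^{\ell-1}\frac{\alpha/2+i}{N-1-\alpha/2+i}=O(\ell^{\alpha+1-N})=o(\ell^{-2})\,.
\]
Dropping the last term in~(\ref{distance}), we get
\[
\frac{\mathcal I_\alpha(\mu)}{\mathcal I_\alpha(\sigma)}\leq\frac{1+t^2\eps^2c_\ell}{Z^2}\leq 1+\eps^2t\bigg(tc_\ell-\frac\alpha 2\bigg)+O(\eps^3)\,.
\]
We conclude by fixing $\ell$ so large that $tc_\ell<\alpha/2$, and then taking $\eps$ small.\par

Assume now that $N=3$, and let $\mu$ be the image of $(1+L\eps v)\sigma$. Calling $P_\ell$ the Legendre polynomial, the Funk--Hecke formula gives
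\begin{gather*}
\iint v(\theta)v(\theta')\ln|\theta-\theta'|^2\,d\sigma\,d\sigma=\frac 12\int_{-1}^1P_\ell(y)\ln(1-y)\,dy=-\frac 1L\,,\\
\iint\frac{(v(\theta)-v(\theta'))^2}{|\theta-\theta'|^2}\,d\sigma\,d\sigma=\frac 12\int_{-1}^1\frac{1-P_\ell(y)}{1-y}\,dy=\sum_{i=1}^\ell\frac 1i\,.
\end{gather*}
Moreover, $2\int u(1+L\eps v)\,d\sigma=(L-1)\eps^2+O(\eps^3)$. We take the logarithm in~(\ref{distance}), and we expand it using that $|u-u'|\leq C\eps|\theta-\theta'|$. This gives
\[
\iint\ln|y-x|^2\,d\mu\,d\mu-\iint\ln|y-x|^2\,d\sigma\,d\sigma=\eps^2\bigg((L-1)-L+\sum_{i=1}^\ell\frac 1i\bigg)+O(\eps^3)\,,
\]
and for $\ell=3$ the coefficient of $\eps^2$ is $5/6$. We fix a small $\eps$, and we rescale $\mu$ so that its support has diameter less than $2$ and the above difference is still positive. For both $\mu$ and $\sigma$ we have $\mathcal I_\alpha=1-\alpha\iint\ln|y-x|+O(\alpha^2)$ as $\alpha\searrow 0$, so the thesis holds for every small $\alpha>0$.
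\end{proof}

\begin{proof}[Proof of Theorem~\ref{Break}]
We test the energy with the measure of Lemma~\ref{isodiam}, rescaled by a factor $1/2$. Its attractive energy vanishes as $\beta\to\infty$, hence
\begin{equation}\label{upper}
\limsup_{\beta\to\infty}\ \min_\P\E<2^\alpha\,\mathcal I_\alpha(\sigma)\,.
\end{equation}
Suppose that there are radial minimizers $\mu_\beta$ along a sequence $\beta\to\infty$. By~(\ref{upper}), for every $r>1$ we have $\mu_\beta\otimes\mu_\beta(\{|y-x|\geq r\})\leq Cr^{-\beta}$. By symmetry, the left hand side is at least $\mu_\beta(\{|x|\geq r\})/2$, so the sequence is tight. A limit point $\mu_\infty\in\P_{\rm rad}$ has support of diameter at most $1$, and then it is concentrated in $\overline B_{1/2}$. By lower semicontinuity, along the corresponding subsequence we find
\[
\liminf\E(\mu_\beta)\geq\mathcal I_\alpha(\mu_\infty)\geq 2^\alpha\,\mathcal I_\alpha(\sigma)\,,
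\]
which contradicts~(\ref{upper}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALT} A. Alvino, P.-L. Lions, G. Trombetti, Comparison results for elliptic and parabolic equations via symmetrization: a new approach, Differential Integral Equations {\bf 4} (1991).

\bibitem{BT} A.J. Bernoff, C.M. Topaz, A primer of swarm equilibria, SIAM J. Appl. Dyn. Syst. {\bf 10} (2011).

\bibitem{BCH} A. Burchard, R. Choksi, E. Hess-Childs, On the strong attraction limit for a class of nonlocal interaction energies, Nonlinear Anal. {\bf 198} (2020).

\bibitem{BCT} A. Burchard, R. Choksi, I. Topaloglu, Nonlocal shape optimization via interactions of attractive and repulsive potentials, Indiana Univ. Math. J. {\bf 67} (2018).

\bibitem{BR} V.S. Buyarov, E.A. Rakhmanov, Families of equilibrium measures in an external field on the real axis, Sb. Math. {\bf 190} (1999).

\bibitem{CCP} J.A. Ca\~nizo, J.A. Carrillo, F.S. Patacchini, Existence of compactly supported global minimisers for the interaction energy, Arch. Ration. Mech. Anal. {\bf 217} (2015).

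\bibitem{CP} D. Carazzato, A. Pratelli, On the existence and boundedness of minimizing measures for a general form of non-local energies, arXiv preprint (2022).

\bibitem{CDM} J.A. Carrillo, M.G. Delgadino, A. Mellet, Regularity of local minimizers of the interaction energy via obstacle problems, Comm. Math. Phys. {\bf 343} (2016).

\bibitem{CFP} J.A. Carrillo, A. Figalli, F.S. Patacchini, Geometry of minimizers for the interaction energy with mildly repulsive potentials, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 34} (2017).

\bibitem{CHM} J.A. Carrillo, Y. Huang, S. Martin, Explicit flock solutions for Quasi-Morse potentials, European J. Appl. Math. {\bf 25} (2014).

\bibitem{CMP} J.A. Carrillo, S. Martin, V. Panferov, A new interaction potential for swarming models, Phys. D {\bf 260} (2013).

\bibitem{CS} J.A. Carrillo, R. Shu, From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials, Calc. Var. Partial Differential Equations {\bf 62} (2023).

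\bibitem{CL} C. Clark, R.S. Laugesen, Maximizing Riesz capacity ratios: conjectures and theorems, arXiv:2410.14809.

\bibitem{DCBC} M.R. D'Orsogna, Y.-L. Chuang, A.L. Bertozzi, L.S. Chayes, Self-propelled particles with soft-core interactions: patterns, stability, and collapse, Phys. Rev. Lett. {\bf 96} (2006).

\bibitem{FH} R.C. Fetecau, Y. Huang, Equilibria of biological aggregations with nonlocal repulsive-attractive interactions, Phys. D {\bf 260} (2013).

\bibitem{Get} R.K. Getoor, First passage times for symmetric stable processes in space, Trans. Amer. Math. Soc. {\bf 101} (1961).

\bibitem{Lan} N.S. Landkof, Foundations of Modern Potential Theory, Springer (1972).

\bibitem{LRC} H. Levine, W.-J. Rappel, I. Cohen, Self-organization in systems of self-propelled particles, Phys. Rev. E {\bf 63} (2000).

\bibitem{LL} E.H. Lieb, M. Loss, Analysis, second edition, American Mathematical Society (2001).

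\bibitem{Lop} O. Lopes, Uniqueness and radial symmetry of minimizers for a nonlocal variational problem, Commun. Pure Appl. Anal. {\bf 18} (2019).

\bibitem{SSV} R.L. Schilling, R. Song, Z. Vondra\v{c}ek, Bernstein Functions: Theory and Applications, second edition, De Gruyter (2012).

\bibitem{Shu1} R. Shu, Extended convexity and uniqueness of minimizers for interaction energies, arXiv:2503.09948.

\bibitem{Shu2} R. Shu, Break of radial symmetry for a class of attractive-repulsive interaction energy minimizers, arXiv:2412.20248.

\bibitem{ST} R. Shu, E. Tadmor, Newtonian repulsion and radial confinement: convergence towards steady state, Math. Models Methods Appl. Sci. {\bf 31} (2021).

\bibitem{Tal} G. Talenti, Elliptic equations and rearrangements, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 3} (1976).

\end{thebibliography}

\end{document}
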